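\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{ruleenv}{Reduction Rule}
\newcommand{\proofstep}[1]{\par\smallskip\noindent\textbf{#1}\enspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\sep}{sep}
\setlist{itemsep=2pt,topsep=4pt}
\setlist[enumerate]{label=(\roman*)}

\title{A Polynomial-Time Approximation Scheme for\\ Packing Odd Cycles in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

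\begin{abstract}
\textsc{Odd Cycle Packing} is the problem of finding as many disjoint odd cycles as possible. On planar graphs, the best approximation ratios known to us are $3+\eps$ for vertex-disjoint cycles and $2$ for edge-disjoint cycles. We give a deterministic polynomial-time approximation scheme for both versions. It also packs cycles through prescribed edges, $T$-cuts, and edge-disjoint paths in fully planar instances that satisfy the cut condition.

The algorithm has three stages. First, we select a set of retained faces and divide it into groups that are cheap to connect. Second, for each group we drop all disjointness constraints except those near a light spanner of the dual, and solve the resulting relaxation almost optimally. Its solution may overload the original graph heavily, so we remember only how each cycle divides the retained faces. Third, we redraw the cycles, deciding the side of every other face from its distance record. The main technical step shows that this can be done for all groups together while losing only a small fraction of the cycles.
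\end{abstract}

\section{Introduction}

An odd cycle packing in an undirected graph is a family of odd cycles, no two of which have a common vertex. We consider the following optimization problem.

\medskip\noindent
\fbox{\begin{minipage}{0.96\linewidth}
\textsc{Odd Cycle Packing}\par\smallskip
\textbf{Input.} An undirected graph $G$.\par\smallskip
\textbf{Task.} Find a largest family of pairwise vertex-disjoint odd cycles in $G$.
\end{minipage}}
\medskip

The edge version asks for edge-disjoint cycles instead. Both versions remain NP-hard on planar graphs, where they have constant-factor approximations~\cite{FHRV07,STV23}. To our knowledge, it has been open whether either has a polynomial-time approximation scheme (PTAS). The usual layering and treewidth arguments do not apply directly. A single cycle can cross arbitrarily many layers, and a large grid need not contain any odd cycle.

We answer the question for both versions. Throughout, $n$ is the number of vertices and edges of the input, and $\OPT$ is the optimum.

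\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$, a deterministic algorithm finds at least $(1-\eps)\OPT$ vertex-disjoint odd cycles in a planar graph in time $n^{O(\eps^{-16})}$. The same holds for edge-disjoint odd cycles.
\end{theorem}

This is the case $M=E(G)$ of part (i) of the next theorem.

\begin{theorem}\label{thm:general}
Let $G$ be a planar multigraph with a set $M$ of marked edges. In both the vertex-disjoint and the edge-disjoint setting, one can find in deterministic time $n^{O(\eps^{-16})}$:
\begin{enumerate}
\item at least $(1-\eps)\OPT$ disjoint cycles, each with an odd number of marked edges;
\item at least $(1-\eps)\OPT$ disjoint cycles, each with at least one marked edge;
\item at least $\OPT-\eps|M|$ disjoint cycles, each with exactly one marked edge.
\end{enumerate}
In each case, $\OPT$ refers to cycles of the stated kind.
\end{theorem}

Three further schemes follow. Marking the duals of the edges of a $T$-join in (i) gives a PTAS for packing edge-disjoint $T$-cuts in planar graphs. Marking all edges in (ii) gives a PTAS for edge-disjoint cycle packing in planar graphs.

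Part (iii) is the maximum disjoint paths problem in \emph{fully planar} instances, where the supply edges and the demand edges $M$ together form a planar graph. If the cut condition holds, all demands can be routed fractionally within the edge capacities~\cite{Seymour81}. A constant fraction of them then have edge-disjoint paths~\cite{GKS22,STV23}. Hence (iii) is a PTAS for edge-disjoint paths in these instances.

\subsection{Related Work}

\paragraph{Odd cycles in planar graphs.}
Kr\'al' and Voss~\cite{KV04} proved that a planar graph can be made bipartite by deleting at most twice as many edges as its maximum number of edge-disjoint odd cycles. Fiorini, Hardy, Reed, and Vetta~\cite{FHRV07} proved a linear bound for the vertex version. They obtained constant-factor approximations for both packing problems, with ratio $2$ for the edge version.

\paragraph{Other families of cycles.}
The closest earlier result is the $(3+\eps)$-approximation of Schlomberg, Thiele, and Vygen~\cite{STV23}. It applies to uncrossable families of cycles in planar graphs, including the three in Theorem~\ref{thm:general}. For edge-disjoint packing of arbitrary cycles, Caprara, Panconesi, and Rizzi~\cite{CPR03} obtained ratio $2+\eps$.

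Edge-disjoint paths is NP-complete in fully planar instances~\cite{MP93}. Constant-factor approximations for its maximization version are due to Garg, Kumar, and Seb\H{o}~\cite{GKS22} and to Huang, Mari, Mathieu, Schewior, and Vygen~\cite{HMMSV21}.

\paragraph{Distance records.}
Our starting point is the kernel of Sheng and Xiao~\cite{SX26} for \textsc{Planar Directed Feedback Vertex Set}. They arrange disjoint directed cuts of the dual in a tree and fix the positions of a retained vertex set. They then move every other vertex to a position determined by its truncated distances from that set, and the cuts stay disjoint.

For them, this is a step in a safety proof. We use the same principle as a rounding algorithm, in a setting where distances are only approximately preserved. In undirected graphs, the repositioning takes the form of growing balls, as in the classical duality between $T$-joins and $T$-cuts~\cite{EJ73}.

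\paragraph{Approximation schemes for network design.}
We borrow three tools developed for minimization problems: Klein's subset spanner~\cite{Klein06}, his contraction decomposition~\cite{Klein08}, and prize-collecting clustering. The last is due to Bateni, Hajiaghayi, and Marx~\cite{BHM11} and builds on the method of Goemans and Williamson~\cite{GW95}.

In network design, a solution in the spanner is automatically feasible, and the difficulty is to show that it is good. Here the situation is reversed. A spanner of the dual gives a relaxation, and most of our work goes into restoring feasibility.

\subsection{Technical Overview}

We identify a cycle with the set of faces inside it. If a family of disjoint cycles separates two faces $m$ times, then every curve between these faces passes through at least $m$ vertices or edges. Our algorithm rests on a converse: it is enough to enforce these distance inequalities for pairs of \emph{retained} faces, and even to enforce them only approximately.

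\paragraph{1. Choosing and grouping the retained faces.}
We compute a set $X$ of size $O(\OPT)$ that meets all the relevant cycles, and retain the faces incident with $X$. Whether a cycle is odd then depends only on how it divides the retained faces. We split these faces into groups that can be connected at total cost $O(|X|/\eps)$.

\paragraph{2. Solving a relaxation for each group.}
A subset spanner approximately preserves the distances within a group. We require disjointness only near this spanner. After a few deletions, the relaxed instance has bounded treewidth, and dynamic programming solves it.

\paragraph{3. Redrawing cycles from distance records.}
The relaxed solution satisfies the distance inequalities up to a factor $1+O(\eps)$. We uncross it and discard a periodic set of nesting levels. This repairs the inequalities for distant pairs. Those for nearby pairs already hold, because both sides are integers. Distance records then extend the solution to all faces.

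\paragraph{4. Combining the groups.}
Cycles from different groups may still collide. We therefore process the groups in order and route each around the cycles already drawn. We keep those cycles so close to their own group that avoiding them changes the relevant distances by a factor of only $1+O(\eps)$.

\medskip
Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:groups}--\ref{sec:return} carry out these four steps.

\section{Preliminaries}\label{sec:prelim}

We assume that $1/(60\eps)$ is an integer and is at least $2$. We will rescale $\eps$ at the end. Families of sets may have repeated members.

\subsection{Valid Cycles and Resources}

Let $A$ be the set of positive odd integers, the set of positive integers, or $\{1\}$. These choices correspond to the three parts of Theorem~\ref{thm:general}. A cycle is \emph{valid} if its number of marked edges lies in $A$. Each choice has the following property:
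\begin{equation}\label{eq:sum}
\text{if a sum of nonnegative integers lies in $A$, then so does one of its terms.}
\end{equation}

An \emph{instance} consists of a connected plane multigraph $G$, the marked set $M$, and a set $R$ of vertices, called \emph{resources}, that contains an end of every edge. A \emph{packing} is a family of valid cycles, no two of which share a resource.

For the vertex version, take $R=V(G)$. For the edge version, subdivide every edge, let $R$ be the new vertices, and mark one half of each marked edge. Loops are removed by subdivision, and different components are treated separately.

\subsection{Face Sets and Distances}

Let $\Lambda$ be the planar bipartite graph that joins each resource to its incident faces, with all edge lengths $1/2$. It is connected. A \emph{step} moves between two faces incident with a common resource. Thus the distance $d(s,t)$ between two faces in $\Lambda$ is the least number of steps from $s$ to $t$.

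For a set $Y$ of faces, let $\delta(Y)$ be the set of edges of $G$ with exactly one side in $Y$. Put $a(Y)=|\delta(Y)\cap M|$. We call $Y$ \emph{valid} if $a(Y)\in A$. It \emph{splits} a resource if that resource is incident with a face in $Y$ and a face outside $Y$. For a family $\cY$, let $\sep_{\cY}(s,t)$ count the members containing exactly one of $s,t$.

\begin{lemma}\label{lem:sets}
\leavevmode
\begin{enumerate}
\item The faces inside a valid cycle form a valid set, which splits exactly the resources on the cycle.
\item If $Y$ is valid, then $\delta(Y)$ contains a valid cycle, and $Y$ splits all resources on that cycle.
\item If $Y_1,Y_2$ are valid, then $Y_1\cap Y_2$ and $Y_1\cup Y_2$ are both valid, or $Y_1\setminus Y_2$ and $Y_2\setminus Y_1$ are both valid.
\end{enumerate}
\end{lemma}
\begin{proof}
A resource is split by $Y$ exactly when it is an end of an edge of $\delta(Y)$. This gives (i). All degrees in $\delta(Y)$ are even, so it decomposes into cycles. Now \eqref{eq:sum} gives (ii).

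For (iii), arrange $Y_1\cap Y_2$, $Y_1\setminus Y_2$, the complement of $Y_1\cup Y_2$, and $Y_2\setminus Y_1$ as the corners of a square, in this order. Validity is invariant under complementation, so any two adjacent corners have a valid union. We need two opposite valid corners.

If $A$ consists of the odd integers, adjacent corners have values $a(\cdot)$ of different parity. If $A$ consists of the positive integers, no two adjacent corners both have value zero. In either case the claim follows.

Let $A=\{1\}$, and let $e_j$ be the marked edge in $\delta(Y_j)$. If $e_1=e_2$, this edge joins opposite corners. Otherwise, the two edges lie on adjacent sides of the square. In both cases, two opposite corners have value one.
\end{proof}

\subsection{Known Results}

The first result combines the primal--dual algorithm of Goemans and Williamson~\cite{GW98} with the constant integrality gap of the cycle packing linear program~\cite{STV23}.

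\begin{theorem}\label{thm:cover}
There is an absolute constant $c_0$ with the following property. In parts (i) and (ii) of Theorem~\ref{thm:general}, one can compute in polynomial time at most $c_0\OPT$ vertices (in the edge version, edges) that meet every valid cycle.
\end{theorem}

\begin{theorem}[Klein~\cite{Klein06}]\label{thm:spanner}
Suppose that a vertex set $Q$ of a planar graph with edge lengths lies in a connected subgraph of length $L$. One can compute in polynomial time a connected subgraph of length $O(\eps^{-4}L)$ that contains $Q$ and preserves all distances within $Q$ up to a factor $1+\eps$.
\end{theorem}

\begin{theorem}[Klein~\cite{Klein08}]\label{thm:contraction}
For every $p\geq1$, the edges of a planar graph can be partitioned in polynomial time into $p$ classes such that contracting any one class leaves treewidth $O(p)$.
\end{theorem}

We also use three standard facts about treewidth. A planar graph of treewidth $w$ has a square grid minor of side $\Omega(w)$~\cite{RST94}. If a family of pairwise intersecting connected vertex sets has no hitting set of size less than $m$, then the treewidth is at least $m-1$~\cite{ST93}. The treewidths of a connected plane graph and its dual differ by at most one~\cite{BMT03}.

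\section{Grouping the Retained Faces}\label{sec:groups}

This section selects the faces that determine validity and divides them into groups. It also constructs the sets that will later keep the groups from interfering with each other.

\subsection{Retained Faces and Clusters}

Given $X\subseteq R$, call a face \emph{retained} if it is incident with a resource of $X$. A \emph{cluster} is a component of the subgraph of $\Lambda$ induced by $X$ and the retained faces.

\begin{lemma}\label{lem:retained}
In polynomial time, we can choose $X\subseteq R$ and modify $M$, without changing which cycles are valid, so that:
\begin{enumerate}
\item $X$ meets every valid cycle;
\item the two sides of every marked edge are retained faces of the same cluster;
\item $|X|\leq|M|$ for the original $M$ if $A=\{1\}$, and $|X|\leq c_0\OPT$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
A marked edge with an end in $X$ satisfies (ii). If $A=\{1\}$, it suffices to put one resource end of each marked edge in $X$. Otherwise, take $X$ from Theorem~\ref{thm:cover}.

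Suppose that $A$ consists of the odd integers. Every cycle of $G-X$ has an even number of marked edges. Hence the marked edges of $G-X$ are exactly its edges leaving some vertex set $B$. Toggle the mark on every edge of $G$ leaving $B$. The parity of each cycle is unchanged, and every marked edge now has an end in $X$.

Suppose that $A$ consists of the positive integers. Unmark the bridges of $G$. A marked edge with no end in $X$ is a bridge of $G-X$. Its two sides are distinct faces of $G$ that lie in one face of $G-X$. They are therefore joined by steps through resources of $X$.
\end{proof}

We fix this set $X$. By (i), $\OPT\leq|X|$.

\subsection{Forming the Groups}

A \emph{jump} moves between two faces of the same cluster. A \emph{walk} is a sequence of steps and jumps, and its \emph{length} is its number of steps. A walk \emph{crosses} a set $U$ of clusters if it visits both a cluster in $U$ and a cluster outside $U$.

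The following lemma is a variant of prize-collecting clustering~\cite{BHM11,GW95}, with an indivisible budget for each resource of $X$.

\begin{lemma}\label{lem:groups}
In polynomial time, we can partition the clusters into groups $\Gamma_1,\ldots,\Gamma_q$ and assign a set $U_x$ of clusters to each $x\in X$ so that:
\begin{enumerate}
\item The sets $U_x$ form a laminar family. Each $U_x$ contains the cluster of $x$, and contains no cluster from a group later than that of $x$.
\item A walk of length $L$ crosses $U_x$ for at most $\eps L$ resources $x$.
\item For each $i$, the resources of the clusters in $\Gamma_i$ lie in a connected subgraph $S_i$ of $\Lambda$. The total length of these subgraphs is $O(|X|/\eps)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\proofstep{Growing a forest.}
Contract each cluster of $\Lambda$ to one node, and place on it one token for each of its resources. Start with the edgeless spanning forest, and call the vertex sets of its components \emph{parts}. A part is \emph{active} while it holds a token.

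Every vertex set $B$ has a variable $y_B$, initially zero. The variables of all active parts increase at unit rate. The \emph{load} of an edge is the sum of $y_B$ over the sets $B$ that it leaves. When the load of an edge between two parts reaches its length, we add it to the forest and merge the parts. Thus no load ever exceeds the length of its edge.

Each part also has a clock, which runs while the part is active. When the clock reaches $1/\eps$, we remove a token $x$ from the part, let $U_x$ be the set of clusters in the part, and reset the clock. When two parts that both contain clusters merge, the new clock starts at zero. In any other merge, we keep the clock of the part containing clusters. Simultaneous events are handled one at a time.

The process stops when no token remains. Each token accounts for growth $1/\eps$. There are at most $|X|$ merges that reset the clock, and each discards at most $2/\eps$ of clock time. Therefore $\sum_By_B\leq3|X|/\eps$.

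\proofstep{Counting crossings.}
During the clock period that ends with the removal of $x$, the growing part has cluster set $U_x$. A walk crossing $U_x$ uses an edge leaving each of the sets grown in this period. These sets together contribute at least $1/\eps$ to the loads on the walk. Different tokens account for different portions of the variables. Since the total load on the walk is at most $L$, we obtain (ii).

\proofstep{Pruning.}
Call a set \emph{dead} if it was an inactive part at some moment. While exactly one forest edge leaves some dead set, delete that edge. The groups are the nonempty cluster sets of the remaining components.

Fix a moment of the growth process, and contract the parts of that moment in the pruned forest. The result is a forest in which no inactive part is a leaf. Hence the active parts have average degree at most two. Integrating over time bounds the length of the pruned forest by $2\sum_By_B\leq6|X|/\eps$.

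Now undo the contraction of the clusters. Connecting the resources within the clusters costs at most $|X|$ in total. Each end of a forest edge needs at most one further edge to reach a resource of its cluster. This proves (iii).

\proofstep{Ordering the groups.}
Let $\mathcal B$ consist of the final parts and the dead sets used in pruning. This is a laminar family of dead sets. By induction on the deletions, two nodes lie in the same remaining component exactly when they belong to the same members of $\mathcal B$.

Let $B_\Gamma$ be the smallest member containing the group $\Gamma$, and order the groups by nondecreasing $|B_\Gamma|$. If another group $\Gamma'$ meets $B_\Gamma$, then $B_{\Gamma'}\subsetneq B_\Gamma$, so $\Gamma'$ is earlier. Every token $x$ of $\Gamma$ was removed by the time $B_\Gamma$ was an inactive part. Thus $U_x\subseteq B_\Gamma$. Parts only merge, so the sets $U_x$ are laminar. This proves (i).
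\end{proof}

Write $X_i$ and $Z_i$ for the resources and the faces of the clusters in $\Gamma_i$. Let $M_i$ be the marked edges whose sides lie in $Z_i$. The sets $M_i$ partition $M$. A cycle or face set is \emph{$i$-valid} if it is valid when only $M_i$ is marked. A face set $Y$ is $i$-valid exactly when $Y\cap Z_i$ is valid.

\section{A Relaxation of Bounded Treewidth}\label{sec:relax}

We now treat each group separately. We first discard most disjointness constraints, then bound the treewidth, and finally solve the remaining instance.

\subsection{Keeping the Resources near a Spanner}

Apply Theorem~\ref{thm:spanner} to $X_i$ in $\Lambda$, and call the resulting subgraph $W_i$. By Lemma~\ref{lem:groups}(iii),
\begin{equation}\label{eq:size}
\sum_i|V(W_i)|=O(\eps^{-5}|X|).
\end{equation}
Let $R_i$ be the set of resources at distance at most $2/\eps+1$ from $W_i$. This set may be large. It contains $X_i$ and an end of every edge of $M_i$.

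\begin{lemma}\label{lem:stretch}
Any $s,t\in Z_i$ are joined by at most $(1+3\eps)d(s,t)$ steps through resources of $R_i$.
\end{lemma}
\begin{proof}
Both faces have a neighbor in $X_i$. If $d(s,t)\leq2/\eps$, all resources on a shortest $s$--$t$ path lie in $R_i$. Otherwise, join the two neighbors within $W_i$. The resulting route has length at most
\[
1+(1+\eps)(d(s,t)+1)\leq(1+3\eps)d(s,t).\qedhere
\]
\end{proof}

\begin{ruleenv}\label{rule:relax}
Obtain $G_i$ from $G$ by contracting all edges with no end in $R_i$ and deleting the loops that arise. Its resources are $R_i$, and its marked edges are $M_i$.
\end{ruleenv}

\begin{lemma}\label{lem:relax}
We have $\sum_i\OPT(G_i)\geq\OPT$. Every valid cycle of $G_i$ lifts to an $i$-valid cycle of $G$ with the same vertices from $R_i$.
\end{lemma}
\begin{proof}
By \eqref{eq:sum}, each cycle of an optimal packing is $i$-valid for some $i$. Assign it to one such $i$. Its image in $G_i$ is a closed trail with the same edges of $M_i$. By \eqref{eq:sum} again, this trail contains a valid cycle. The cycles assigned to $i$ share no resource.

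Conversely, a cycle of $G_i$ can be routed along a path through each contracted set that it visits. These paths contain no vertex of $R_i$ and no edge of $M_i$.
\end{proof}

\subsection{Bounding the Treewidth}

Because $R_i$ may be large, we cannot afford to delete a fixed fraction of it. We will instead apply the contraction decomposition to a graph with one vertex for each vertex of $W_i$. The following standard grid argument transfers the treewidth bound back.

\begin{lemma}\label{lem:radius}
Let $r\geq1$. Suppose that $Q$ is obtained from a planar graph $H$ by contracting the members of a partition of $V(H)$ into connected sets of diameter at most $2r$. Then $\tw(H)=O(r(\tw(Q)+1))$.
\end{lemma}
\begin{proof}
Take a $t\times t$ grid minor of $H$ with $t=\Omega(\tw(H))$, and put $m=\lfloor t/(6r+6)\rfloor$. We may assume $m\geq2$. In the central square of side $\lfloor t/3\rfloor$, choose $m$ rows and $m$ columns with spacing $2r+2$.

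Two grid vertices in different chosen rows are separated by $2r+1$ disjoint concentric grid cycles. By planarity, their branch sets are at distance greater than $2r$ in $H$. The same holds for columns. Each contracted set therefore meets at most one chosen row and at most one chosen column.

The unions of a chosen row and a chosen column map to pairwise intersecting connected sets of $Q$. Any set of fewer than $m$ vertices of $Q$ misses a row and a column, and thus misses one of these sets. Hence $\tw(Q)\geq m-1$.
\end{proof}

\begin{lemma}\label{lem:treewidth}
In polynomial time, we can find sets $D_i\subseteq R_i$ such that $\sum_i|D_i|\leq\eps|X|$ and $\tw(G_i-D_i)=O(\eps^{-8})$ for every $i$.
\end{lemma}
\begin{proof}
\proofstep{An auxiliary planar graph.}
Let $H$ have as vertices the resources of $R_i$ and their incident faces. Include all edges of $\Lambda$ between them, and the duals of the edges of $G$ with an end in $R_i$.

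These dual edges form a connected graph, since $W_i$ is connected and shortest paths from $R_i$ to $W_i$ stay in $H$. They therefore form the dual of $G_i$. Thus $H$ is this dual with a star inserted in the face of each resource, and it is planar. Every vertex of $H$ is within $r=4/\eps+3$ edges of $W_i$.

Take a breadth-first forest of $H$ rooted at $V(W_i)$. Contracting its trees and simplifying gives a planar graph $Q$ with at most $3|V(W_i)|$ edges.

\proofstep{Choosing the deleted resources.}
Apply Theorem~\ref{thm:contraction} to $Q$, and let $C$ be a smallest class. For each edge of $C$, join the two roots by a path of at most $2r+1$ edges on the vertices of their trees. Let $P$ be the union of these paths.

For every edge of $P$, put one resource in $D_i$. For an edge of $\Lambda$, take its resource end. For a dual edge, take an end in $R_i$ of the corresponding edge of $G$. Then
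\[
|D_i|\leq3(2r+1)|V(W_i)|/p.
\]
By \eqref{eq:size}, a suitable $p=O(\eps^{-7})$ gives the required total size.

\proofstep{The treewidth.}
Up to loops and parallel edges, $Q/C$ arises from $H/P$ by contracting sets of radius at most $r$. Lemma~\ref{lem:radius} gives $\tw(H/P)=O(rp)=O(\eps^{-8})$.

Let $H'$ be obtained from $H$ by contracting the stars of all resources in $D_i$. This identifies the ends of every edge of $P$, so $H'$ is a minor of $H/P$, up to loops. Deleting a vertex of a plane graph merges its incident faces. Hence the dual of each component of $G_i-D_i$ is a minor of $H'$, and the bound follows by duality.
\end{proof}

\subsection{Solving the Relaxation}

Many cycles may pass through a vertex that is not a resource. The dynamic program therefore counts partial cycles, as is customary for edge-disjoint paths on graphs of bounded treewidth~\cite{ZTN00}.

\begin{lemma}\label{lem:dp}
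An optimal packing in an instance of treewidth $w\geq1$ can be found in time $n^{O(w^2)}$.
\end{lemma}
\begin{proof}
By \eqref{eq:sum}, it is equivalent to maximize the number of edge-disjoint valid closed trails in whose union every resource has degree at most two. Use a nice tree decomposition that introduces each edge once.

A partial solution is a family of edge-disjoint trails in the introduced edges that obeys the degree bound. Each trail is either \emph{finished}, meaning closed and valid, or \emph{open}, with both ends in the current bag. The two ends may coincide. The \emph{type} of a trail with $b$ marked edges is $(b\bmod2,\min\{b,2\})$.

The signature of a partial solution lists the number of finished trails, the degrees of the resources in the bag, and the number of open trails for each pair of ends and each type. There are $n^{O(w^2)}$ signatures.

An introduced edge is either unused or becomes an open trail. At a join node, we add signatures. Both operations are subject to the degree bound. A vertex may be forgotten only if no open trail ends there. At every node, we close the set of attainable signatures under two operations: concatenating two open trails at a common end, and declaring a valid open trail with equal ends finished.

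All these operations depend only on signatures and produce partial solutions. They also produce the restriction of every packing to the introduced edges. A largest packing can thus be recovered from the root.
\end{proof}

The next lemma records everything that we keep from the relaxed solutions.

\begin{lemma}\label{lem:families}
In time $n^{O(\eps^{-16})}$, we can compute families $\cY_i$ of valid subsets of $Z_i$ such that:
\begin{enumerate}
\item $\sum_i|\cY_i|\geq\OPT-\eps|X|$;
\item each resource of $X_i$ is split by at most one member of $\cY_i$;
\item $\sep_{\cY_i}(s,t)\leq(1+3\eps)d(s,t)$ for all $s,t\in Z_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Solve each $G_i-D_i$ by Lemmas~\ref{lem:treewidth} and~\ref{lem:dp}. Deleting a resource destroys at most one cycle of a packing, so Lemma~\ref{lem:relax} gives (i).

Lift the cycles to $G$, take their sets of inside faces, and intersect these sets with $Z_i$. Before the intersection, each resource of $R_i$ is split at most once. This gives (ii), since all faces at a resource of $X_i$ lie in $Z_i$. Every set separating $s$ and $t$ splits a resource on the route from Lemma~\ref{lem:stretch}, which gives (iii).
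\end{proof}

\section{Distance-Based Reconstruction}\label{sec:rebuild}

Fix a group $\Gamma_i$. We develop four operations that turn $\cY_i$ into face sets splitting disjoint sets of resources. The second and third restore disjointness within the group. The first and fourth keep the result close to the group, which Section~\ref{sec:return} will need.

\subsection{Localizing and Uncrossing}

For a face set $Y$ and a set $U$ of clusters, we write $Y\cap U$ for the faces of $Y$ in clusters of $U$. The notation $Y\subseteq U$ has the corresponding meaning.

\begin{lemma}\label{lem:localize}
In polynomial time, we can compute a laminar family $\cL_i$ of $|\cY_i|$ valid subsets of $Z_i$, with distinct labels $x(Y)\in X_i$, such that $Y\subseteq U_{x(Y)}$ for every member and
\[
\sep_{\cL_i}(s,t)\leq(1+4\eps)d(s,t)\qquad(s,t\in Z_i).
\]
\end{lemma}
\begin{proof}
\proofstep{Assigning labels.}
Add the single clusters and the set of all clusters to the laminar family of sets $U_x$. Given $Y\in\cY_i$, descend from the largest member, always choosing a child $U$ for which $Y\cap U$ is valid. Such a child exists by \eqref{eq:sum}, because no marked edge has its sides in different clusters.

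We reach a cluster $K$ such that $Y\cap U$ is valid for every member $U$ containing $K$. In particular, $K$ has faces both inside and outside $Y$. Since $K$ is connected, $Y$ splits one of its resources $x$. Replace $Y$ by $Y\cap U_x$, with label $x$. The labels are distinct by Lemma~\ref{lem:families}(ii).

If $Y\cap U_x$ separates $s$ and $t$, then $Y$ or $U_x$ separates them. By Lemma~\ref{lem:groups}(ii), the latter happens for at most $\eps d(s,t)$ labels. This proves the stated inequality.

\proofstep{Uncrossing.}
Suppose that two members $Y_1,Y_2$, with labels $x_1,x_2$, intersect and neither contains the other. Then $U_{x_1}$ and $U_{x_2}$ intersect, so we may assume $U_{x_1}\subseteq U_{x_2}$. By Lemma~\ref{lem:sets}(iii), one of the pairs
\[
(Y_1\cap Y_2,\ Y_1\cup Y_2)\qquad\text{and}\qquad(Y_1\setminus Y_2,\ Y_2\setminus Y_1)
\]
consists of valid sets. Replace $(Y_1,Y_2)$ by that pair, keeping the labels in the same order. The inclusions $Y\subseteq U_{x(Y)}$ still hold, and no pair of faces is separated more often than before.

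The second replacement decreases $\sum|Y|$. The first preserves this sum and increases $\sum|Y|^2$. The process therefore ends after polynomially many replacements.
\end{proof}

For a laminar family of nonempty sets, write $Y'\prec Y$ if $Y'\subsetneq Y$, and order equal members linearly. Members that are incomparable under $\prec$ are disjoint.

\subsection{Making the Distance Inequalities Exact}

\begin{lemma}\label{lem:thin}
Let $\cL$ be a laminar family of nonempty subsets of $Z_i$. Let $d'$ assign a nonnegative integer to each pair of faces of $Z_i$. Suppose that $\sep_{\cL}\leq(1+\eta)d'$, where $p=1/(3\eta)$ is a positive integer. We can delete at most $3\eta|\cL|$ members so that the remaining family satisfies $\sep\leq d'$.
\end{lemma}
\begin{proof}
The depth of a member is the number of members above it in $\prec$. Delete the members whose depths lie in a least populated residue class modulo $p$.

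Fix $s,t$, and put $\sigma=\sep_{\cL}(s,t)$. We need only consider $\sigma>d'(s,t)$. Integrality then gives $\eta d'(s,t)\geq1$, and hence $\eta\sigma\geq1$.

The members separating $s$ and $t$ form at most two chains, each with consecutive depths. At least $\sigma/p-2$ of them are deleted. The number remaining is at most
\[
\sigma-3\eta\sigma+2\leq(1-\eta)\sigma\leq d'(s,t).\qedhere
\]
\end{proof}

\subsection{Extending Sets by Distance Records}

We next decide on which side of each set the other faces lie. To allow for obstacles, suppose that the faces are partitioned into \emph{cells} that must not be divided. Assume that every face of $Z_i$ is a cell by itself.

Let $d'$ be the least number of steps between two cells when movement inside a cell is free. For a set $B$ of cells, let $N[B]$ consist of the cells at distance at most one from $B$. If $B$ splits a resource, then all faces at that resource lie in $N[B]$.

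Let $\cL$ be a laminar family of valid subsets of $Z_i$ with $\sep_{\cL}\leq d'$ on $Z_i$. For $t\in Y\in\cL$, let $h_Y(t)$ count the members $Y'\prec Y$ that contain $t$. Define
\[
\widehat Y=\{v: d'(t,v)\leq h_Y(t)\text{ for some }t\in Y\}.
\]
Thus the side of a cell $v$ depends only on its \emph{distance record}
\[
\bigl(\min\{d'(t,v),|\cL|\}\bigr)_{t\in Z_i}.
\]
The next lemma is our undirected counterpart of the repositioning argument in~\cite[Section~5.3]{SX26}.

\begin{lemma}\label{lem:extend}
For all $Y,Y'\in\cL$:
\begin{enumerate}
\item $\widehat Y\cap Z_i=Y$, so $\widehat Y$ is $i$-valid;
\item if $Y'\prec Y$, then $N[\widehat{Y'}]\subseteq\widehat Y$;
\item if $Y,Y'$ are incomparable, then $N[\widehat{Y'}]\cap\widehat Y=\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly $Y\subseteq\widehat Y$. If $t\in Y$ and $s\in Z_i\setminus Y$, then $d'(s,t)\geq\sep_{\cL}(s,t)\geq h_Y(t)+1$. This proves (i).

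If $Y'\prec Y$ and $t\in Y'$, then $h_Y(t)\geq h_{Y'}(t)+1$. This proves (ii).

If (iii) failed, some $t\in Y$ and $t'\in Y'$ would have distance at most $h_Y(t)+h_{Y'}(t')+1$. However, at least $h_Y(t)+h_{Y'}(t')+2$ members separate them.
\end{proof}

\subsection{Shrinking the Extended Sets}

A set $\widehat Y$ may spread over a large part of the graph. We replace it by a subset $Y^\circ$ that is held together by smaller members.

Process $\cL$ from the bottom of $\prec$ upwards. For a member $Y$, consider the finest partition of the cells of $\widehat Y$ with the following two properties:
\begin{itemize}
\item For every $Y'\prec Y$, the set $N[Y'^\circ]$ lies in one class.
\item If both sides of an edge of $M_i$ lie in $\widehat Y$, they lie in one class.
\end{itemize}
The first condition makes sense by Lemma~\ref{lem:extend}(ii). By the second condition and \eqref{eq:sum}, some class is $i$-valid. Let $Y^\circ$ be such a class. It contains a face of $Z_i$, and $Y^\circ\cap Z_i\subseteq Y$.

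Say that $Y$ \emph{absorbs} $Y'$ if $Y'\prec Y$ and $N[Y'^\circ]\subseteq Y^\circ$. This relation is transitive. If $Y$ is processed after $Y'$ and does not absorb it, then $N[Y'^\circ]\cap Y^\circ=\emptyset$. This follows from the construction when $Y'\prec Y$, and from Lemma~\ref{lem:extend}(iii) otherwise. In particular, two members, neither of which absorbs the other, cannot absorb a common member.

\begin{lemma}\label{lem:shrink}
No resource is split by two of the sets $Y^\circ$. Moreover, let $Y\in\cL$ and let $u,v$ be cells of $N[Y^\circ]$. There is a family $\cE$, consisting of $Y$ and some members absorbed by $Y$, and a route from $u$ to $v$ such that:
\begin{enumerate}
\item the route uses at most $4|\cE|$ steps between cells, and otherwise only jumps in clusters of $\Gamma_i$;
\item it visits a face of every member of $\cE$.
\end{enumerate}
\end{lemma}
\begin{proof}
All faces at a resource split by $Y'^\circ$ lie in $N[Y'^\circ]$. Every later set $Y^\circ$ contains this neighborhood or avoids it. This proves the first statement.

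\proofstep{Building a connected graph.}
By induction, we construct a connected graph of steps and jumps that has at most $2|\cE|$ steps and contains $u$, $v$, and a face of every member of $\cE$.

Use at most two steps to join $u$ and $v$ to cells $u',v'\in Y^\circ$. If $u'=v'$, redefine $v'$ to be a face of $Y^\circ\cap Z_i$. If the two cells are still equal, take $\cE=\{Y\}$.

Otherwise, the definition of $Y^\circ$ gives a nonempty sequence of links from $u'$ to $v'$. Each link either joins the sides of an edge of $M_i$, or joins two cells of $N[Y'^\circ]$ for a member $Y'$ absorbed by $Y$. We may choose each $Y'$ maximal under absorption among the members absorbed by $Y$. By shortcutting, we may also assume that each occurs once.

A link of the first kind is a jump. Replace each link of the second kind by the graph given by induction for $Y'$. The families obtained for different links are disjoint. Let $\cE$ be their union together with $Y$.

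The resulting graph is connected and has at most $2|\cE|$ steps. A link of either kind supplies a face of $Y$, so the graph meets every member of $\cE$.

\proofstep{Obtaining the route.}
A route from $u$ to $v$ can visit all vertices of this graph while using each edge at most twice.
\end{proof}

\section{Returning to Disjoint Cycles}\label{sec:return}

It remains to apply these operations to all groups without creating conflicts between them. We first state the invariant and its consequences, and then process one more group.

\subsection{Footprints of Earlier Groups}

For each processed group $\Gamma_j$, we keep a family $\cP_j$ of $j$-valid face sets with distinct labels $x(P)\in X_j$. We also keep a list of face sets $F$, called \emph{footprints}, and a partition of $\cP_j$ into subfamilies $\cP_F$, one for each footprint. They satisfy the following conditions.
\begin{enumerate}[label=(F\arabic*)]
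\item If a member of $\cP_F$ splits a resource, then all faces at that resource lie in $F$.
\item For any $u,v\in F$, there are a nonempty $\cE\subseteq\cP_F$ and a $u$--$v$ walk of length at most $8|\cE|$. This walk jumps only in clusters of $\Gamma_1,\ldots,\Gamma_j$, and it visits a cluster of $U_{x(P)}$ for every $P\in\cE$.
\end{enumerate}

\begin{lemma}\label{lem:avoid}
A footprint of $\Gamma_j$ contains no retained face of a later group.
\end{lemma}
\begin{proof}
Suppose that $u$ is such a face, and apply (F2) with $v=u$. By Lemma~\ref{lem:groups}(i), the walk crosses $U_{x(P)}$ for every $P\in\cE$. Lemma~\ref{lem:groups}(ii) gives $|\cE|\leq8\eps|\cE|$, which is impossible.
\end{proof}

Suppose now that $\Gamma_1,\ldots,\Gamma_{i-1}$ have been processed. Let the cells form the finest partition of the faces in which every earlier cluster and every earlier footprint lies in one cell. By Lemma~\ref{lem:avoid}, each face of $Z_i$ is a cell by itself. Let $d'$ be the resulting distance. A \emph{leap} moves between two faces of one earlier footprint.

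\begin{lemma}\label{lem:flatten}
\leavevmode
\begin{enumerate}
\item Consider a sequence of $\ell$ steps and any number of jumps and leaps that visits $Z_i$. There is a walk of length at most $\ell/(1-8\eps)$ that has the same ends and visits all faces of $Z_i$ on the sequence. All its new jumps lie in earlier clusters.
\item For all $s,t\in Z_i$,
\[
d(s,t)\leq\frac{1+\eps}{1-8\eps}\,d'(s,t).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
\proofstep{Removing leaps.}
By cutting the sequence at its visits to $Z_i$, we may assume that it meets $Z_i$ only at one or both ends. If it leaps more than once in a footprint, replace everything from the first such leap to the last by a single leap. We may therefore assume that each footprint is used at most once.

Replace every leap by a walk from (F2). The associated families $\cE$ are disjoint. Let $m$ be their total size. The new walk has length $L\leq\ell+8m$.

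For each of these $m$ members $P$, the walk visits a cluster of $U_{x(P)}$. It also visits $Z_i$, which lies outside $U_{x(P)}$ by Lemma~\ref{lem:groups}(i). The labels are distinct, so Lemma~\ref{lem:groups}(ii) gives $m\leq\eps L$. Hence $L\leq\ell/(1-8\eps)$.

\proofstep{Removing jumps.}
A shortest route between the cells $s$ and $t$ consists of $d'(s,t)$ steps, together with leaps and jumps in earlier clusters. Apply (i), and let $L$ be the length of the resulting walk.

If this walk jumps in a cluster, it crosses $U_x$ for every resource $x$ of that cluster. All such clusters together therefore have at most $\eps L$ resources. These resources and those used by the $L$ steps connect $s$ to $t$ in $\Lambda$. Thus $d(s,t)\leq(1+\eps)L$.
\end{proof}

\subsection{Processing the Next Group}

\begin{lemma}\label{lem:next}
In polynomial time, we can construct $\cP_i$ and its footprints so that (F1) and (F2) hold and $|\cP_i|\geq(1-60\eps)|\cY_i|$. Each member of $\cP_i$ is valid with respect to all of $M$. It splits no resource that is split by another member of $\cP_1,\ldots,\cP_i$.
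\end{lemma}
\begin{proof}
\proofstep{Construction.}
Take $\cL_i$ from Lemma~\ref{lem:localize}. By Lemma~\ref{lem:flatten}(ii), on $Z_i$ we have
\[
\sep_{\cL_i}\leq\frac{(1+4\eps)(1+\eps)}{1-8\eps}\,d'\leq(1+20\eps)d'.
\]
Lemma~\ref{lem:thin}, with $\eta=20\eps$, gives a subfamily $\cL$ of the required size with $\sep_{\cL}\leq d'$. Extend and shrink its members as in Section~\ref{sec:rebuild}. Let $\cP_i$ consist of the sets $Y^\circ$, with labels $x(Y)$.

For each member $Y$ that is absorbed by no other member, declare $F=N[Y^\circ]$ a footprint. Let $\cP_F$ consist of $Y^\circ$ and the sets $Y'^\circ$ with $Y'$ absorbed by $Y$. These subfamilies partition $\cP_i$.

\proofstep{The invariant.}
Every $Y'^\circ\in\cP_F$ satisfies $N[Y'^\circ]\subseteq F$, which gives (F1).

For (F2), take the route from Lemma~\ref{lem:shrink} between the cells of $u$ and $v$. Movement inside a cell can be carried out by leaps and jumps in earlier clusters. The route visits $Z_i$, so Lemma~\ref{lem:flatten}(i) turns it into a walk of length at most
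\[
4|\cE|/(1-8\eps)\leq8|\cE|.
\]
This walk still visits a face of each $Y'\in\cE$, and $Y'\subseteq U_{x(Y')}$.

\proofstep{Validity.}
Each $Y^\circ$ is $i$-valid. The sides of a marked edge of an earlier group lie in one cell, so this edge is not in $\delta(Y^\circ)$. By Lemma~\ref{lem:avoid}, now applied to $\Gamma_i$, both sides of a marked edge of a later group lie outside $Y^\circ$. Thus $Y^\circ$ is valid.

\proofstep{Disjointness.}
Lemma~\ref{lem:shrink} handles two members of $\cP_i$. If an earlier set splits a resource, then all faces at that resource lie in one cell by (F1). No union of cells splits it.
\end{proof}

\subsection{Proof of the Main Theorems}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general}]
Compute $X$, the groups, and the families $\cY_i$ by Lemmas~\ref{lem:retained}, \ref{lem:groups}, and~\ref{lem:families}. Apply Lemma~\ref{lem:next} for $i=1,\ldots,q$.

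We obtain valid face sets, no two of which split the same resource. Lemma~\ref{lem:sets}(ii) turns them into a packing. Since $\OPT\leq|X|$, its size is at least
\[
(1-60\eps)(\OPT-\eps|X|)\geq\OPT-61\eps|X|.
\]

By Lemma~\ref{lem:retained}, $|X|\leq c_0\OPT$ in parts (i) and (ii), and $|X|\leq|M|$ in part (iii). Decreasing $\eps$ by a constant factor gives the stated guarantees. The dynamic programs take time $n^{O(\eps^{-16})}$, and all other steps take polynomial time. Every step is deterministic.
\end{proof}

\section{Conclusion}

We have given approximation schemes for packing odd cycles, and cycles through prescribed edges, in planar graphs. They rest on the fact that a packing can be rebuilt from the way it divides the retained faces. The rebuilding tolerates a small relative error in the distances, which makes spanners usable for these maximization problems.

\paragraph{Improving the running time.}
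We have not optimized the exponent. Its dependence on $\eps$ comes from counting open trails in Lemma~\ref{lem:dp}. We do not know whether a running time of $f(\eps)n^{O(1)}$ is possible.

\paragraph{Disjoint paths with many demands.}
For arbitrary fully planar instances, our error is additive in the number of demands. This does not give a PTAS when only a vanishing fraction of the demands can be routed. In that case, the retained faces can be too expensive to connect.

\paragraph{Directed cycles.}
The repositioning argument of Sheng and Xiao~\cite{SX26} works with directed distances. However, our spanner and clustering steps use symmetric distances, so our scheme does not cover directed cycles or general uncrossable families.

\section*{Statement on the Use of AI}

This paper and its proofs were produced by an AI system. They have not been independently reviewed.

\end{document}
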